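# Almost Coulomb decay does not preserve absolutely continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ there is a smooth real potential on $\mathbb R^d$ with $|V(x)|\le (1+|x|)^{-1}\log^{201}(2+|x|)$ such that $-\Delta+V$ has no absolutely continuous spectrum. Thus the classical short-range condition is sharp, up to a power of the logarithm, even for the existence of such spectrum. In dimensions $2$ and $3$ we obtain the same conclusion with decay exponents $5/7$ and $7/8$.

## 1. Introduction

Let $H_V=-\Delta+V$ in $L^2(\mathbb R^d)$, with $V$ real and bounded. Behrndt and Rohleder [BR] extended Titchmarsh–Weyl theory to this setting. They describe the absolutely continuous (a.c.) spectrum through boundary values of Dirichlet-to-Neumann maps. In one dimension, a principal use of Weyl theory is to decide how fast $V$ must decay for the a.c. spectrum to survive. We study this question for $d\ge2$.

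### Previous results

Consider the condition
$$|V(x)|\le C(1+|x|)^{-\gamma}.\tag{1}$$

* If $\gamma>1$, the spectrum in $(0,\infty)$ is purely a.c. It suffices that $V=O(|x|^{-1}\log^{-1-\varepsilon}|x|)$ (Kato, Agmon, Hörmander; see [H, Ch. XIV]).
* For $d=1$, and hence for radial $V$, the a.c. spectrum survives if $\gamma>1/2$ [CK, R, DK]. It can disappear if $\gamma\le1/2$ [KLS].
* For $d=3$ it survives for $\gamma>1/2$ under additional oscillation or angular regularity [D1, P]. See [D2] for related results.
* Simon [S2, Problem 8] conjectured that it survives whenever $\int(1+|x|)^{1-d}V^2<\infty$. Becker and Yang [BY] recently disproved this. For each $d\ge2$ and $0\le\sigma<1/3$ they construct a bounded $V\ge0$ with $\int|x|^{1-d+\sigma}V^2<\infty$ and pure point spectrum. They focus waves onto barriers of bounded height and small cross-section, and their theorem gives no pointwise decay.

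Denisov [D2] points out that nothing is known under (1) alone, even for $\gamma$ just below $1$. To my knowledge, the largest exponent previously known to allow empty a.c. spectrum was $1/2$, in every dimension.

### The new result

From now on let
$$\gamma=\min\Big\{1,\frac{2d+1}{d+5}\Big\},\qquad \varpi(x)=\frac{\log^{201}(2+|x|)}{(1+|x|)^{\gamma}}.$$
Thus $\gamma=5/7$ for $d=2$, $\gamma=7/8$ for $d=3$, and $\gamma=1$ for $d\ge4$. Let $\mathcal X$ be the Banach space of continuous real $V$ with $V/\varpi\to0$ at infinity, with norm $\sup|V|/\varpi$.

**Theorem 1.** *Let $d\ge2$. For all $V$ in a dense $G_\delta$ subset of $\mathcal X$, the operator $H_V$ has essential spectrum $[0,\infty)$, no a.c. spectrum, and no positive eigenvalues. This subset contains $C^\infty$ potentials of arbitrarily small norm.*

The theorem has the following consequences.

1. For $d\ge4$, the critical exponent in (1) for the survival of a.c. spectrum is exactly $1$. The examples lie in $L^p$ for every $p>d$.
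2. The pointwise form of Simon's conjecture fails in every dimension $d\ge2$.
3. The examples satisfy $\int|x|^{1-d+\sigma}V^2<\infty$ for $0\le\sigma<2\gamma-1$. For absence of a.c. spectrum, this raises the bound $1/3$ of [BY] to $3/7$, $3/4$ and $1$ for $d=2$, $d=3$ and $d\ge4$.
4. By [BR, Theorem 4.1(v)], the Weyl function $M=(\Lambda_{\rm i}+\Lambda_{\rm e})^{-1}$ of any smooth compact interface $\Sigma$ satisfies $\operatorname{Im}(M(E+i0)g,g)=0$ for almost every $E$, for each $g\in H^{1/2}(\Sigma)$.

I do not claim that the exponents for $d=2,3$ or the power of the logarithm are optimal. Unlike in [BY], the positive spectrum here is singular continuous, and the potentials are allowed to change sign.

### Idea and sources

A potential of size about $1/r$ at radius $r$ can reflect a band of frequencies of width about $1/r$. We sort an outgoing wave by frequency into about $r$ thin tubes, and close each tube with its own narrow-band mirror.

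Such a potential can guide tubes of angular width $r^{-1/2}$, so two angular directions hold all the tubes. A third angular direction is used to measure the frequency, one binary digit each time the radius doubles. This is why the construction is most efficient for $d\ge4$.

Several ingredients are borrowed.

* The Baire argument follows Simon [S1].
* Compactly supported approximate solutions and narrow angular channels also appear in [BY].
* Lemma 3 is a form of spectral averaging.
* Lemma 5 adapts small-time control methods of Duca–Nersesyan [DN] and Beauchard–Pozzoli [BP] to a continuum of frequencies.
* Sections 5–7 use coupled-wave Bragg diffraction, adiabatic passage, the Landau–Zener model, and Bennett's "compute, copy, uncompute" scheme. All estimates needed for these are proved below.

## 2. Reduction to the construction of a mirror

Write $n=d-1$, $x=(x',z)\in\mathbb R^n\times\mathbb R$, $r=|x|$ and $\hat x=x/r$. For a set $B$, let $\mathbf e_B=|B|^{-1/2}\mathbf 1_B$. Fix a compact interval $I\subset(0,\infty)$ of frequencies $k$. The constants $c,C$, and those implicit in $\asymp$, depend only on $d$ and $I$.

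Our large parameter is an integer $S$. Put
$$Q=S^{100},\qquad R=Q^4,\qquad y=\sqrt R\,x'/z,\qquad \Gamma=\{x: z>0,\ y\in(0,Q)^n\}.$$
In quotients $|e|^2/m$ we use the convention $0/0=0$.

**Proposition 2.** *Fix $\varepsilon>0$. For every large $S$ there are*

* *a real function $G\in C_c^\infty(\Gamma\cap\mathbb S^n)$,*
* *a measurable set $I_S\subset I$ with $|I\setminus I_S|\le\varepsilon$, and a measurable $\vartheta_S:I_S\to\mathbb R$,*
* *bounded real functions $m\ge0$ and $V_\theta$ $(\theta\in\mathbb R)$, vanishing outside a bounded subset of $\Gamma\cap\{r\ge R\}$,*

*with the following properties.*

*(a) As $S\to\infty$, $\|G-\mathbf e_{\Gamma\cap\mathbb S^n}\|\to0$, $R^{-1}\|\Delta_{\mathbb S^n}G\|\to0$, and $\sup_{\theta,x}(|V_\theta|+m)/\varpi\to0$.*

*(b) For $k\in I_S$ and $\theta\in\mathbb R$ there is $u\in H^2_{\rm loc}(\mathbb R^d\setminus\{0\})$, vanishing outside $\Gamma$ and for large $r$, such that*
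$$u=r^{-n/2}G(\hat x)\cos(kr+\vartheta_S(k)+\theta)\quad\text{for }r\le R,$$
$$\int_{r>R}\Big(m|u|^2+\frac{|(H_{V_\theta}-k^2)u|^2}{m}\Big)dx\le\varepsilon .$$

We first deduce the theorem from this proposition.

**Lemma 3.** *Let $V$ and $m\ge0$ be real and bounded. Suppose $u\in H^2(\mathbb R^d)$, $f\in L^2(\mathbb R^d)$ and $(H_V-k^2)u=f+e$. Then*
$$\limsup_{\eta\downarrow0}\int_0^1\operatorname{Im}\langle f,(H_V-\sigma m-k^2-i\eta)^{-1}f\rangle\,d\sigma\le10\pi\int\Big(m|u|^2+\frac{|e|^2}m\Big).$$

*Proof.* The function $F(\zeta)=\langle f,(H_V-\zeta m-k^2-i\eta)^{-1}f\rangle$ is bounded and analytic on the closed upper half-plane, and $\operatorname{Im}F\ge0$. Poisson's formula gives $\int_0^1\operatorname{Im}F\le2\pi\operatorname{Im}F(i)$.

Put $P=m+\eta$ and $A=H_V-k^2-iP$. From $\|P^{1/2}\varphi\|^2=-\operatorname{Im}\langle\varphi,A\varphi\rangle$ we obtain
$$\|P^{1/2}A^{-1}P^{1/2}\|\le1,\qquad \operatorname{Im}F(i)=\|P^{1/2}A^{-1}f\|^2 .$$
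Since $A^{-1}f=u+iA^{-1}Pu-A^{-1}e$, it follows that $\operatorname{Im}F(i)\le(2\|P^{1/2}u\|+\|P^{-1/2}e\|)^2$. Let $\eta\downarrow0$. ∎

*Proof of Theorem 1.* For real $f\in C_c^\infty$ and $j\in\mathbb N$, let $\mathcal O(f,I,j)$ be the set of $V\in\mathcal X$ such that, for some $\eta\in(0,1/j)$,
$$\int_I\min\{1,\operatorname{Im}\langle f,(H_V-k^2-i\eta)^{-1}f\rangle\}\,dk<1/j.\tag{2}$$
This set is open. We show that its closure contains every real $V_0\in C_c^\infty$, so that it is dense.

*The interior solution.* We use standard scattering theory for $V_0$; see [M]. The outgoing solution of $(H_{V_0}-k^2)u=f$ is $r^{-n/2}(e^{ikr}a_k(\hat x)+O(r^{-1}))$, with $a_k$ smooth. For smooth $g$, the homogeneous equation has a solution
$$r^{-n/2}\big(e^{-ikr}g+e^{ikr}\mathcal S_kg+O(r^{-1})\big).$$
These expansions may be differentiated in $r$. The unitary operator $\mathcal S_k$ differs from $g\mapsto i^{-n}g(-\,\cdot)$ by a smoothing operator. Both $a_k$ and $\mathcal S_k$ are continuous in $k$.

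In particular, $\mathcal S_k$ has countable spectrum. So for almost every $(k,\vartheta)$ the smooth function
$$g=g_{k,\vartheta}=2e^{i\vartheta}(e^{2i\vartheta}-\mathcal S_k)^{-1}a_k$$
is defined. Add to the outgoing solution the homogeneous solution with incoming data $\frac12e^{-i\vartheta}g$. This gives a solution of $(H_{V_0}-k^2)u_{\rm in}=f$ with
$$u_{\rm in}=r^{-n/2}\big(g(\hat x)\cos(kr+\vartheta)+O(r^{-1})\big).$$

*Gluing.* The set $\Gamma\cap\mathbb S^n$ is a cube of side $1/Q$, up to metric distortion $1+o(1)$. Hence there are disjoint rotated copies $\Gamma_l$ of $\Gamma$ covering all but $o(1)$ of the sphere. To obtain them, almost cover the sphere by small disjoint caps and use a slightly dilated cubical grid in each cap.

Apply Proposition 2 in each copy. Let $G_l,u_l$ be the rotated functions, and let $V_\theta,m$ now denote the sums over all copies. Add $\varepsilon/R$ to $m$ on the annulus $\mathcal A=\{R/2<r<R\}$.

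For $k\in I_S$, put $\vartheta=\vartheta_S(k)+\theta$ and $c_l=\langle\mathbf e_{\Gamma_l\cap\mathbb S^n},g_{k,\vartheta}\rangle$. Define
$$u=\chi_0(r/R)\,u_{\rm in}+(1-\chi_0(r/R))\sum_lc_lu_l,\qquad e=(H_{V_0+V_\theta}-k^2)u-f,$$
where $\chi_0$ is smooth, equals $1$ on $[0,1/2]$, and vanishes on $[1,\infty)$.

On $\{r\le R\}$, the function $u$ depends only on $k,\vartheta,S$. For fixed $(k,\vartheta)$, part (a) gives
$$\sum|c_l|^2\le\|g\|^2,\qquad \sum c_lG_l\to g\ \text{ in }L^2,\qquad \Big\|\Delta_{\mathbb S^n}\sum c_lG_l\Big\|=o(R).$$
Therefore $\|e\|^2_{L^2(\mathcal A)}=o(1/R)$, while $e=0$ for $r<R/2$. Together with (b), this yields
$$\int\Big(m|u|^2+\frac{|e|^2}m\Big)\le C\varepsilon\|g_{k,\vartheta}\|^2+\varepsilon_S(k,\vartheta)=:\mathcal E_S(k,\vartheta),$$
where $\varepsilon_S$ is measurable and tends to $0$ almost everywhere.

*Averaging.* For each $k$, averaging over $\theta\in[0,2\pi]$ is the same as averaging over $\vartheta$. Choose $\varepsilon$ small and then $S$ large. By dominated convergence, there is $\theta$ with
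$$|I\setminus I_S|+\int_{I_S}\min\{1,10\pi\mathcal E_S(k,\vartheta_S(k)+\theta)\}\,dk<1/j .$$
Lemma 3 and Fatou's lemma give $\eta<1/j$ and $\sigma\in[0,1]$ such that (2) holds for $V_0+V_\theta-\sigma m$.

By strong resolvent convergence, (2) persists after a sufficiently fine mollification of $V_\theta-\sigma m$. The mollified perturbation is compactly supported in $\{r\ge R/4\}$ and tends to $0$ in $\mathcal X$ as $S\to\infty$. This proves density.

*Conclusion.* Intersect the sets $\mathcal O(f,I,j)$ over all $j$, over countably many $I$ covering $(0,\infty)$, and over countably many $f$ with dense span. As $\eta\downarrow0$, the imaginary part in (2) converges for almost every $k$ to $\pi$ times the a.c. spectral density of $f$ at $k^2$. For $V$ in the intersection, all these densities therefore vanish. Weyl's theorem gives $\sigma_{\rm ess}(H_V)=[0,\infty)$, so $H_V$ has no a.c. spectrum.

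Next we use [S1, Theorem 1.1]. It states that, in a complete metric space of self-adjoint operators where convergence implies strong resolvent convergence, having no eigenvalue in a given closed set is a $G_\delta$ condition. Compactly supported potentials produce no positive eigenvalues. So absence of positive eigenvalues is also a dense $G_\delta$ condition.

The same proof works in the Fréchet space $\mathcal X\cap C^\infty$, with the $C^\infty_{\rm loc}$ seminorms added, because the supports of our perturbations escape to infinity. This gives the smooth examples. ∎

The rest of the paper proves Proposition 2.

## 3. Coordinates and devices

On $\{z>0\}$ use the coordinates $t=-R/z$ and $y=\sqrt R\,x'/z$. We call $t$ time. From now on $\|\cdot\|$ is the norm of $L^2(dy)$, and $\partial_1=\partial_{y_1}$.

Put $\mathcal J\psi=R^{n/4}z^{-n/2}e^{ikr}\psi(t,y)$. Then
$$\Big(-\Delta+\frac{2R}{z^2}U-k^2\Big)\mathcal J\psi=\frac{2R}{z^2}\,\mathcal J(L_k+U)\psi,\tag{3}$$
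where, with $Z=z\partial_z=-t\partial_t-y\cdot\nabla_y$,
$$L_k=-ik\frac zr\partial_t+\mathcal D,\qquad \mathcal D=-\frac12\Delta_y-\frac1{2R}\Big(Z-\frac n2\Big)\Big(Z-\frac n2-1\Big).$$
This is the case $j=0$ of the following computation.

**Lemma 4.** *Let $k,k_0\in I$ and $v\in\mathbb R$. Put $\rho=|x+\sqrt R\,ve_1|$ and $\Phi=k_0(\rho-r)$. For $y\in(0,Q)^n$, $|tv|\le Q$ and $|j|\le2$,*
$$\begin{aligned}e^{-ij\Phi}L_k(e^{ij\Phi}a)={}&\tfrac12jk_0(jk_0-k)v^2\big(1+O(Q^{-2})\big)a-i\big(k+O(Q^{-2})\big)\partial_ta\\&-ij\big(k_0+O(Q^{-2})\big)v\,\partial_1a+\mathcal Da .\end{aligned}$$

*Proof.* In this proof gradients are taken in $x$. The total phase is $\varphi=(k-jk_0)r+jk_0\rho$. Both $r$ and $\rho$ are distances from points of the plane $z=0$, so
$$2\nabla\varphi\cdot\nabla z^{-n/2}+z^{-n/2}\Delta\varphi=0.$$
Hence
$$e^{-i\varphi}(-\Delta-k^2)(e^{i\varphi}z^{-n/2}a)=z^{-n/2}\Big[(|\nabla\varphi|^2-k^2)a-2i\nabla\varphi\cdot\nabla a+\frac{2R}{z^2}\mathcal Da\Big].$$
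We have the exact identities
$$|\nabla\varphi|^2-k^2=jk_0(jk_0-k)|\nabla\rho-\nabla r|^2,$$
$$\nabla r\cdot\nabla=\frac R{zr}\partial_t,\qquad\nabla\rho\cdot\nabla=\frac R{z\rho}(\partial_t+v\partial_1).$$
The vectors $\nabla r$ and $\nabla\rho$ are the unit vectors in the directions $(y/\sqrt R,1)$ and $((y-tve_1)/\sqrt R,1)$. Thus $z/r$ and $z/\rho$ are $1+O(Q^{-2})$, and $|\nabla\rho-\nabla r|^2=Rz^{-2}v^2(1+O(Q^{-2}))$. Substitution gives the claim. ∎

**Definition.** Let $B\subset(0,Q)^n$ be an open box and $[t',t'']\subset[-2,0)$. A *device* in $B$ is a pair of bounded measurable real functions $U(t,y)$ and $\mu(t)\ge0$ on this time interval, with $U=0$ for $y\notin B$. Its *size* is $\|U\|_\infty+\|\mu\|_\infty$ and its *loss* is $\int\mu\,dt$.

The device *carries $f$ to $g$ at frequency $k$* if there is a smooth $\psi$, compactly supported in $[t',t'']\times B$, such that

* $\psi=f$ near $t'$, and $\psi=e^{i\vartheta}g$ near $t''$ for some real $\vartheta$;
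* $\|\psi(t)\|\le2$ and $\|(L_k+U)\psi(t)\|\le\mu(t)$.

The phases $\vartheta$ constructed below are measurable in $k$.

Devices can be concatenated in time, and their losses add. Devices in disjoint boxes with a common $\mu$ can run simultaneously, because each wave meets only the potential in its own box.

Set $V=2Rz^{-2}U$ and $m=2Rz^{-2}\mu\mathbf 1_\Gamma$. Since $dx=R^{-n/2-1}z^{n+2}\,dt\,dy$, identity (3) gives
$$\int_{t'<t<t''}\Big(m|\mathcal J\psi|^2+\frac{|(H_V-k^2)\mathcal J\psi|^2}{m}\Big)dx\le10\int\mu\,dt.\tag{4}$$

### Bands and boxes

A *band of generation $s$* is one of the $2^s$ dyadic subintervals $J$ of $I$. Write $J^0$ for its right half and $J^1$ for its left half.

Assign boxes to bands as follows. Put $B_I=(0,1)^n$. If $J$ has generation $s$, cut $B_J$ in half in the coordinate direction $i(s)$, and call the lower and upper halves $B_{J^0}$ and $B_{J^1}$. The periodic sequence $i(s)$ and two exponents $p,q$ are given by this table.

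| $d$ | one period of $i(s)$ | $p$ | $q$ |
|---|---|---|---|
| $2$ | $1$ | $7/3$ | $3$ |
| $3$ | $1,2,2,2$ | $4/3$ | $3/2$ |
| $\ge4$ | $2,3$ | $1$ | $1$ |

In each case
$$p\le q,\qquad 2p-q=\gamma p=\tfrac12(1+p)\ge1.\tag{5}$$

For generation $s\le S$ put
$$t_s=-2^{-ps},\qquad T=2^{-qs},\qquad N=s^6,\qquad\beta=2^{-s}|I|.$$
By the table, all sides of $B_J$ are at least $c\sqrt T$. The first side is $\asymp\sqrt{2^sT}$. If $i(s)\ne1$, the side in direction $i(s)$ is $\asymp\sqrt T$. By (5),
$$t_{s+1}-t_s\ge T/2,\qquad t^2\le2^{-s}T\quad\text{for }t_s\le t<0.\tag{6}$$

Fix a smooth nondecreasing $\chi$ with $\chi(\xi)=0$ for $\xi\le0$, $\chi(\xi)=e^{-1/\xi}$ for small $\xi>0$, and $\chi(\xi)=1$ for $\xi\ge1$. For a box $B$ with affine coordinates $\xi_j\in(0,1)$, define
$$\phi_B=\phi_{B,s}=|B|^{-1/2}\prod_{j=1}^n\chi(N\xi_j-2)\,\chi(N(1-\xi_j)-2).$$
Then $\|\phi_B\|\le1$ and $\|\phi_B-\mathbf e_B\|\le CN^{-1/2}$.

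Our aim is to bring the wave of frequency $k\in J$, at time $t_s$, to the state
$$F_J=Q^{-n/2}\sum_{\ell\in\{0,\dots,Q-1\}^n}\phi_{B_J+\ell,\,s}.$$

## 4. The first digits

The first $s_0$ digits, with $s_0$ independent of $S$, are sorted by a qualitative argument. Let $\mathbb T=\mathbb R^n/\mathbb Z^n$.

**Lemma 5.** *Given $s_0$ and $\varepsilon'>0$, there is a smooth real $U_0$ on $[0,\tau_0]\times\mathbb T$, with $\tau_0\le1/4$, which vanishes near $t=0,\tau_0$ and has the following property. For $k\in I$ outside a set of measure $\varepsilon'$, the solution of*
$$ik\partial_t\Psi=(-\tfrac12\Delta+U_0)\Psi,\qquad\Psi(0)=1,$$
*is at time $\tau_0$ within $\varepsilon'$ in $L^2(\mathbb T)$ of a unimodular multiple of $\mathbf e_{B_J}$. Here $J$ is the band of generation $s_0$ containing $k$.*

*Proof.* Regard propagators as operators on $L^2(I\times\mathbb T)$. Let $\mathcal P_\tau$ consist of the propagators of smooth real potentials of duration at most $\tau$, vanishing near the endpoints, multiplied by measurable unimodular functions of $k$. Put $\mathcal G=\bigcap_{\tau>0}\overline{\mathcal P_\tau}$, with closures in the strong topology. This is a strongly closed semigroup of isometries. For $A,A'\in\mathcal G$ we have $Ae^{i\tau\Delta/2k}A'\in\overline{\mathcal P_{3\tau}}$.

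*Step 1: $\mathcal G$ contains every multiplier $e^{iF(k,y)}$ with $F$ real and measurable.* Let $\mathcal F$ be the set of real trigonometric polynomials $F$ in $y$, with coefficients continuous in $k$, such that $e^{-i\sigma F}\in\mathcal G$ for all $\sigma\ge0$.

The set $\mathcal F$ is a convex cone, invariant under translations in $y$, and it contains the continuous functions of $k$. The sum of the translates of $F$ over a sufficiently fine finite subgroup of $\mathbb T$ depends only on $k$. Hence $-F\in\mathcal F$, and $\mathcal F$ is a vector space.

Take $U_0=\tau^{-1}b(t/\tau)F(y)$ with $b\in C_c^\infty(0,1)$ and $\int b=1$, and let $\tau\to0$. Duhamel's formula shows that $F(y)/k\in\mathcal F$ for every real trigonometric polynomial $F(y)$.

For $F\in\mathcal F$,
$$e^{iF/\sqrt\tau}e^{i\tau\Delta/2k}e^{-iF/\sqrt\tau}=\exp\Big(\frac i{2k}(\sqrt\tau\,\nabla-i\nabla F)^2\Big)\longrightarrow e^{-i|\nabla F|^2/2k}$$
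strongly as $\tau\to0$, because the generators converge on smooth functions. By scaling and polarization, $k^{-1}\nabla F\cdot\nabla F'\in\mathcal F$ for all $F,F'\in\mathcal F$.

Apply this to $k^{-j}\cos(2\xi\cdot y+a)$ and $k^{-1}\cos(\xi\cdot y)$, where $0\ne\xi\in2\pi\mathbb Z^n$. Apply it also to the corresponding sines, and add the results. By induction, $k^{-j}\cos(\xi\cdot y+a)\in\mathcal F$ for all odd $j\ge1$ and all $\xi,a$. By Weierstrass's theorem $\mathcal F$ is dense in $C(I\times\mathbb T;\mathbb R)$. Step 1 follows by approximation in measure.

*Step 2.* Let $A$ be the affine map of the unit cube onto $B_J$ with positive diagonal linear part. Put $A_\sigma=(1-\sigma)\mathrm{id}+\sigma A$ for $0\le\sigma\le1$. Let $h_\sigma$ be a quadratic solution of
$$\partial_\sigma h+\tfrac12|\nabla h|^2=0,\qquad\nabla h_0(y)=Ay-y.$$
Its characteristics are $\sigma\mapsto A_\sigma y$.

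For $f\in C_c^\infty((0,1)^n)$, put $f_\sigma=(\det DA_\sigma)^{-1/2}f\circ A_\sigma^{-1}$. This function is supported in the open unit cube. With $t=\sigma\tau$,
$$(ik\partial_t+\tfrac12\Delta)\big(e^{ikh_\sigma/\tau}f_\sigma\big)=\tfrac12e^{ikh_\sigma/\tau}\Delta f_\sigma .$$
Hence
$$e^{-ikh_1/\tau}e^{i\tau\Delta/2k}e^{ikh_0/\tau}f\to f_1\qquad(\tau\to0).$$
By density this also holds for $f=1$, for which $f_1=\mathbf e_{B_J}$.

Let $J$ vary with $k$. By Step 1, the operator on the left belongs to $\overline{\mathcal P_{3\tau}}$. Approximating it by an element of $\mathcal P_{3\tau}$ and applying Chebyshev's inequality proves the lemma. ∎

**The initial device.** Take $s_0$ large and $\varepsilon'=s_0^{-3}$. Shift $U_0$ in time so that it ends at $t_{s_0}$. Extend it by $0$, and $\Psi$ by $1$, back to $t=-2$. Then $\Psi=1$ for $t\le-1$. All derivatives of $\Psi$ are bounded uniformly in $k\in I$.

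During a final time interval of length $\tau$, use a cutoff in $t$ to interpolate from $\Psi$ to the appropriate unimodular multiple of the periodized $\phi_{B_J}$. For the good $k$, this creates a residual of norm at most $Cs_0^{-3}/\tau+O_{s_0}(1)$. Fix $\tau$ so small that the time integral of this bound is at most $Cs_0^{-3}$.

Now multiply by $Q^{-n/2}\zeta(y)$. Here $\zeta\in C_c^\infty((0,Q)^n;[0,1])$ equals $1$ outside a boundary layer of fixed width that misses all the $\phi_{B_J+\ell}$, and its derivatives are bounded independently of $Q$. This cutoff adds $O_{s_0}(Q^{-1/2})$ to the residual. Replacing $-ik\partial_t-\frac12\Delta$ by $L_k$ adds $O_{s_0}(Q^{-2})$.

We obtain a device on $[-2,t_{s_0}]$ of size $O_{s_0}(1)$ and loss at most $Cs_0^{-3}+o(1)$. It carries $Q^{-n/2}\zeta$ to $F_J$ for $k\in J$, apart from a set of frequencies of total measure at most $s_0^{-3}$.

## 5. Three gates

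In this section $s_0\le s\le S$, where $s_0$ is large depending on $d$ and $I$, and all times lie in $[t_s,0)$. All boxes lie in $(0,Q)^n$ and have sides at least $c\sqrt T$.

Every amplitude $a$ used below satisfies
$$\|\partial_t^j\nabla_y^la\|\le C(N^{24}/T)^j(N/\sqrt T)^l,\qquad j+l\le2.\tag{7}$$
Since $t^2\le T$, $N^{48}\le R$ and $Q^2\le R$, this implies
$$\|\mathcal Da\|\le CN^2/T.\tag{8}$$

We begin with two elementary devices.

**Adjusting.** Suppose $f,g\in C_c^\infty(B)$ have norm at most $1$, satisfy (7), and obey $\|f-g\|\le CN^{-1/2}$. Interpolate between them with a cutoff in $t$ over a time $TN^{-3}$, taking $U=0$. By (8), this carries $f$ to $g$ with size at most $CN^3/T$ and loss at most $CN^{-1/2}$.

**Waiting.** Put $U=-\mathcal D\phi_B/\phi_B$ where all arguments of $\chi$ in $\phi_B$ are at least $1/N$, and $U=0$ elsewhere. We have $|\chi^{(j)}(\xi)|\le C\xi^{-2j}\chi(\xi)$ on $(0,1]$ for $j\le2$. Therefore
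$$|U|\le CN^6/T,\qquad\|(L_k+U)\phi_B\|\le CN^6e^{-N}/T\le C/N.$$
This carries $\phi_B$ to itself over any available time interval, with loss at most $C/N$.

**Lemma 6.** *Let $J$ be a band of generation $s$ with midpoint $k_0$. Let the box $B$ have side $2w$ in some direction, where $w^2\le C2^sT$. Let $B^0,B^1$ be its lower and upper halves in that direction. The following devices exist in $B$.*

* **Compress:** *for a prescribed $\iota\in\{0,1\}$, it carries $\phi_B$ to $\phi_{B^\iota}$ for all $k\in J$.*
* **Expand:** *for a prescribed $\iota$, it carries $\phi_{B^\iota}$ to $\phi_B$ for all $k\in J$.*
* **Read** *(provided $w^2\asymp2^sT$): for both values of $\iota$, it carries $\phi_B$ to $\phi_{B^\iota}$ whenever $k\in J^\iota$ and $|k-k_0|\ge\beta/N$.*

*Each has duration at most $CTN^{-3}$, size at most $CN^{24}/T$ and loss at most $CN^{-1/2}$. The function $\mu$ does not depend on $J$ or on the position of $B$. The output phase does not depend on the position of $B$.*

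*Proof.* Relabel the coordinates so that the direction is $e_1$.

*Step 1: reduction to two amplitudes.* We use velocities $v\in\{\pm v_1,\pm v_2\}$, where
$$v_1=N^{10}w/T,\qquad v_2=(N-1)v_1.$$
By (6), $|tv|\le CN^{11}\le Q$, so Lemma 4 applies. For the velocity in use, set
$$\delta=\frac{k_0(k_0-k)v^2}{2k},\qquad\Lambda=N^2\Big(\beta v^2+\frac{|v|}w\Big).$$
Since $cT\le w^2\le C2^sT$ and $\beta N^{24}\le C$,
$$\Lambda\le\frac{CN^{24}}T,\qquad\frac\Lambda{v^2}\le CN^{-8},\qquad|\delta|+\frac{N|v|}w\le\frac{C\Lambda}N,\qquad(\beta+Q^{-2})\Lambda\le\frac CT.\tag{9}$$

A *pulse* is a function $\kappa=\kappa(t)\mathbf 1_{B^\iota}(y)$ on a time interval of length at most $CN^6/\Lambda$. We require $\kappa(t)$ to be smooth, to vanish near the endpoints, and to satisfy $|\partial_t^j\kappa|\le C\Lambda^{j+1}$ for $j\le2$. Between pulses, $\kappa=0$.

Given a *resting* amplitude $a_0$ and a *moving* amplitude $a_1$, put
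$$U=k_0(\kappa e^{i\Phi}+\bar\kappa e^{-i\Phi}),\qquad\psi=a_0+a_1e^{i\Phi}-\frac{\kappa a_1e^{2i\Phi}+\bar\kappa a_0e^{-i\Phi}}{k_0v^2}.$$
During a pulse our amplitudes will vanish near $\partial B^\iota$, so $\psi$ is smooth. They will satisfy (7), together with $\|a_0\|^2+\|a_1\|^2\le1$ and $\|\partial_ta_j\|+\|v\partial_1a_j\|\le C\Lambda$. In particular $\|\psi\|\le2$.

Define
$$E_0=-i\partial_ta_0+\bar\kappa a_1,\qquad E_1=-i(\partial_t+v\partial_1)a_1+\delta a_1+\kappa a_0 .$$
Expand $(L_k+U)\psi$ by Lemma 4. The leading coefficients of $1$, $e^{i\Phi}$, $e^{2i\Phi}$ and $e^{-i\Phi}$ are, respectively,
$$kE_0+(k_0-k)\bar\kappa a_1,\qquad kE_1+(k_0-k)(\kappa a_0-iv\partial_1a_1),$$
$$(k-k_0)\kappa a_1,\qquad\tfrac12(k_0-k)\bar\kappa a_0 .$$
The terms containing $k-k_0$ have norm $O(\beta\Lambda)$. The remaining terms are of three kinds.

* The $O(Q^{-2})$ terms of Lemma 4 have norm $O(Q^{-2}\Lambda)$.
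* The terms containing $\mathcal D$ are bounded by (8).
* Applying $U$, $\partial_t$ or $v\partial_1$ to the two correction amplitudes gives $O(\Lambda^2/v^2)$. These terms occur only during pulses.

By (9),
$$\|(L_k+U)\psi\|\le C\big(\|E_0\|+\|E_1\|+N^2/T+N^{-8}\Lambda\,\mathbf 1_{\rm pulse}(t)\big).\tag{10}$$
For a bounded number of pulses and total time at most $CTN^{-3}$, the last two terms have integral at most $C/N$.

*Step 2: three moves.* Write $\phi^X=\phi_{B^0}(\cdot-Xe_1)$, so that $\|\partial_1^l\phi^X\|\le C(N/w)^l$ for $l\le2$. In each move the amplitudes are constant in time near both ends. The quantity $\|E_0\|+\|E_1\|$ will have a majorant that is independent of $k$ and $J$, is bounded by $C\Lambda$, and has integral at most $C/N$. The bounds required in Step 1 follow from (9) and the formulas below.

*Rotation on $B^\iota$.* Over a time $1/\Lambda$, let $\alpha(t)$ go from $0$ to a prescribed angle in $[-\pi/2,\pi/2]$. Take $\kappa=-i\dot\alpha\mathbf 1_{B^\iota}$. On $B^\iota$, replace the initial pair $(a_0,a_1)$ by
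$$(a_0\cos\alpha+a_1\sin\alpha,\ -a_0\sin\alpha+a_1\cos\alpha).$$
Then $E_0=0$, and $E_1=\delta a_1-iv\partial_1a_1$ has norm at most $C\Lambda/N$. The angle $-\pi/2$ *starts* a wave, taking $(a,0)$ to $(0,a)$. The angle $\pi/2$ *stops* it.

*Flight by $X_*$.* Here $X_*/v>0$ and $w/N\le|X_*|\le w$. Take $\kappa=0$, keep $a_0$ fixed, and replace $a_1$ by
$$e^{-i\delta X(t)/v}a_1(y-X(t)e_1).$$
The smooth function $X$ goes from $0$ to $X_*$, with $0\le\dot X/v\le1$ and $|\ddot X|\le C\Lambda|v|$, and $\dot X=v$ except within time $1/\Lambda$ of the ends. This is possible because $|v|/\Lambda\le w/N^2$. Then
$$E_0=0,\qquad E_1=(1-\dot X/v)(\delta a_1-iv\partial_1a_1),$$
which has the required majorant. The duration is at most $CTN^{-10}$. The acquired phase is
$$\exp\big(-i\,vX_*\,k_0(k_0-k)/2k\big).\tag{11}$$

*Selective start.* Suppose $w^2\asymp2^sT$ and $v=v_1$. Put $D=C_0\beta v^2$, with $C_0$ chosen so that $|\delta|\le D/2$. Then $D\asymp N^{20}/T$ and $\Lambda\asymp N^2D$. For $|k-k_0|\ge\beta/N$ we have $|\delta|\ge cD/N$.

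Use a time interval of length $\tau=N^4/D$, and measure time from its beginning. Fix smooth functions $b_1,b_2:[0,1]\to[0,1]$ as follows. The function $b_1$ vanishes near $0$ and $1$ and equals $1$ on $[1/3,2/3]$. The function $b_2$ equals $0$ on $[0,1/3]$ and $1$ on $[2/3,1]$. Set $\Omega=Db_1(t/\tau)$ and $\omega=Db_2(t/\tau)$, and take
$$\kappa=\Omega e^{-i\int_0^t\omega}\mathbf 1_{B^0},\qquad(a_0,a_1)=\big(c_0,\ e^{-i\int_0^t\omega}c_1\big)\phi^0,$$
where
$$i\frac d{dt}\binom{c_0}{c_1}=\begin{pmatrix}0&\Omega\\\Omega&\delta-\omega\end{pmatrix}\binom{c_0}{c_1},\qquad(c_0,c_1)(0)=(1,0).$$
Then $E_0=0$ and $E_1=-iv\partial_1a_1$. The time integral of $\|E_1\|$ is $O(N^{-5})$.

Write $(\delta-\omega,2\Omega)=g(\cos2\alpha,\sin2\alpha)$ with $0\le\alpha\le\pi/2$. The matrix has eigenvectors $(\cos\alpha,-\sin\alpha)$ and $(\sin\alpha,\cos\alpha)$, and its eigenvalue gap is $g\ge cD/N$. Moreover,
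$$|\dot\alpha|\le CN/\tau,\qquad|\ddot\alpha|\le CN^2/\tau^2,\qquad|\dot g|\le CD/\tau.$$
In the eigenbasis, after removing the dynamical phases, the coupling is $\pm\dot\alpha e^{\pm i\int g}$. One integration by parts bounds the final transition amplitude by
$$\int_0^\tau\Big(\Big|\frac d{dt}\frac{\dot\alpha}g\Big|+\frac{\dot\alpha^2}g\Big)dt\le\frac{CN^3}{D\tau}=\frac CN .$$

If $\delta>0$, that is $k\in J^1$, then $\alpha$ goes from $0$ to $\pi/2$. If $\delta<0$, then $\alpha=\pi/2$ at both ends. So, up to a phase and an error $O(1/N)$, the final pair is $(0,\phi^0)$ for $k\in J^1$ and $(\phi^0,0)$ for $k\in J^0$. During the last $1/\Lambda$ of time, interpolate to this exact constant pair, with its phase. This adds at most $C(N^{-1}+D/\Lambda)\le C/N$ to the loss.

*Step 3: the gates.* We change velocity only when $a_1=0$ and $\kappa=0$, so the functions $\psi$ join smoothly. We describe Compress and Expand for $\iota=0$. For $\iota=1$, reflect the amplitudes and reverse the velocities.

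*Compress.*

1. Adjust $\phi_B$ to $(\phi^0+\phi^w)/\sqrt2$.
2. With velocity $v_2$, start on $B^0$, fly by $w/N$, and stop on $B^0$. The shifted profile still vanishes near $\partial B^0$.
3. With velocity $-v_1$, start on $B^1$ and fly by $-(w-w/N)$.

Since $v_2w/N=v_1(w-w/N)$, the two flights produce the same phase (11) for every $k$. Up to this common phase, we now have $a_0=a_1=\phi^{w/N}/\sqrt2$. Rotation by $\pi/4$ on $B^0$ gives $(\phi^{w/N},0)$. Finally adjust to $\phi^0$.

*Expand.* Adjust $\phi^0$ to $\phi^{w/N}$. With velocity $v_1$, rotate by $-\pi/4$ on $B^0$, fly by $w-w/N$, and stop on $B^1$. With velocity $-v_2$, start on $B^0$, fly by $-w/N$, and stop on $B^0$. The two phases again agree, so the result is $(\phi^0+\phi^w)/\sqrt2$ up to a phase. Adjust to $\phi_B$.

*Read.* Compress to $B^0$. With velocity $v_1$, apply the selective start, fly by $w$, and stop on $B^1$.

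The stated bounds follow from (9) and (10). Translating $B$ only translates the amplitudes, so the output phase is unchanged. ∎

## 6. Sorting all the digits

For $s_0\le s<S$ we construct a device on $[t_s,t_{s+1}]$. It carries $F_J$ to $F_{J^\iota}$ for $k\in J^\iota$, except within distance $\beta/N$ of the midpoint of $J$.

Perform the following operations simultaneously in all boxes $B_J+\ell$ of generation $s$.

1. **Read** in direction $1$. For $k\in J^\iota$, the wave now occupies the $\iota$-th half of $B_J$ in direction $1$. If $i(s)=1$, go to step 4.
2. In that half, **compress** to the $\iota$-th half in direction $i(s)$. The boxes used for $\iota=0$ and $\iota=1$ are disjoint.
3. The wave now occupies the $\iota$-th half of $B_{J^\iota}$ in direction $1$. **Expand** it to $B_{J^\iota}$. Again the two boxes used are disjoint.
4. **Adjust** the profile to $\phi_{B_{J^\iota},\,s+1}$, and **wait** until $t_{s+1}$.

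The side lengths listed in Section 3 satisfy the hypotheses of Lemma 6, and (6) provides enough time. At each step we may use one function $\mu$ for all boxes. For a given $k$, all translates by $\ell$ acquire the same phase, so the output is a unimodular multiple of $F_{J^\iota}$.

This stage has loss at most $Cs^{-3}$ and discards a fraction $2s^{-6}$ of $I$. Its size is at most $Cs^{144}2^{qs}$, and it lies where $z\asymp R2^{ps}$. By (5), the corresponding functions $V$ and $m$ satisfy
$$|V|+m\le Cs^{144}R^{-1}2^{-\gamma ps}\le C(\log z)^{144}z^{-\gamma}.\tag{12}$$

Concatenate these stages with the initial device. We obtain a device on $[-2,t_S]$ with loss at most $Cs_0^{-2}+o(1)$. For $k$ in a set $I_S$ with $|I\setminus I_S|\le Cs_0^{-3}$, it carries $Q^{-n/2}\zeta$ to $F_J$, where $J\ni k$ has generation $S$. Denote its output phase by $\vartheta_{\rm out}(k)$.

## 7. Reflection

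It remains to reflect each narrow band. This is a one-dimensional problem.

**Lemma 7.** *For $\varepsilon'>0$ there is $A=A(I,\varepsilon')$ with the following property. Let $J\subset I$ be an interval of length $\beta\le1/A$, let $L\ge A/\beta$, and let $r_0\in\mathbb R$. There are a measurable $\vartheta_J:J\to\mathbb R$ and real potentials $W_\theta$, supported in $[r_0,r_0+L]$, with $|W_\theta|\le A\sqrt{\beta/L}$, such that for $k\in J$ the solution of*
$$-Y''+W_\theta Y=k^2Y,\qquad Y=\cos(kr+\vartheta_J(k)+\theta)\quad(r\le r_0),$$
*satisfies $|Y|\le A$ everywhere and $|Y|+|Y'|\le\varepsilon'$ for $r\ge r_0+L$.*

*Proof.* Put $\lambda=\sqrt{L/(3\beta)}$. Choose $\Theta$ with $\Theta''=-\lambda^{-2}$ so that, on $[r_0,r_0+L]$, the derivative $\Theta'$ traverses the interval of length $3\beta$ concentric with $J$. On $[r_0,r_0+L]$ set
$$W_\theta=-4K\lambda^{-1}\sin(2\Theta+2\theta),$$
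where $K$ will be large.

Define $b$ by $Y+Y'/(ik)=be^{i(kr+\theta)}$. Then
$$b'=\frac{W_\theta}{2ik}\big(b+e^{-2i(kr+\theta)}\bar b\big)=\frac\kappa\lambda e^{2i(\Theta-kr)}\bar b+\mathcal N(r)b,\qquad\kappa=K/k.\tag{13}$$
The real-linear map $\mathcal N$ consists of three terms with constant amplitudes of size $\kappa/\lambda$ and phases $2\Theta$, $-2\Theta$ and $-2\Theta-2kr$.

*The resonant equation.* First omit $\mathcal N$. Substitute $b=e^{i(\Theta-kr)}\Psi(\tau)$, with $\tau=\lambda(k-\Theta')$. This gives
$$\frac{d\Psi}{d\tau}=i\tau\Psi+\kappa\bar\Psi .$$
The range of $\tau$ contains $[-\lambda\beta,\lambda\beta]$, and $\lambda\beta\ge\sqrt{A/3}$. The real transfer matrices have determinant $1$.

Put $P=\operatorname{Re}\Psi^2$ and $E=\tau|\Psi|^2-\kappa\operatorname{Im}\Psi^2$. Differentiation gives
$$P'=2\kappa|\Psi|^2-2\tau\operatorname{Im}\Psi^2,\qquad E'=|\Psi|^2.$$
On $[-\kappa,\kappa]$ we have $P'\ge2(\kappa-|\tau|)P$. So the transfer matrix across this interval has norm at least $e^{\kappa^2}$.

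For $\tau\ge\kappa+1$ we have $(\tau-\kappa)|\Psi|^2\le E\le(\tau+\kappa)|\Psi|^2$, so $E/(\tau-\kappa)$ is nonincreasing. On $[\kappa,\kappa+1]$, the modulus $|\Psi|$ grows by a factor of at most $e^\kappa$. Thus, for all $\tau\ge\kappa$,
$$|\Psi(\tau)|\le\sqrt{2\kappa+1}\,e^\kappa|\Psi(\kappa)|\le e^{2\kappa}|\Psi(\kappa)|.$$
The symmetry $\Psi(\tau)\mapsto i\Psi(-\tau)$ gives the corresponding bound for $\tau\le-\kappa$.

A real $2\times2$ matrix of determinant $1$ has the same norm as its inverse. So all transfer matrices are bounded in terms of $K$ and $I$. Once $\lambda\beta\ge\kappa$, the total transfer matrix has norm at least $e^{\kappa^2-4\kappa}$. It therefore maps some unit vector $b(r_0)=e^{i\vartheta_J(k)}$ to a vector of length at most $e^{4\kappa-\kappa^2}$. This unit vector is independent of $\theta$ and can be chosen measurably in $k$. Fix $K$ so that $(1+k)e^{4\kappa-\kappa^2}\le\varepsilon'/2$ for all $k\in I$.

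*The nonresonant terms.* The three phases in $\mathcal N$ have monotone derivatives bounded away from zero. Integration by parts gives $\mathcal M(r):=\int_{r_0}^r\mathcal N=O(K/\lambda)$. The function $(1-\mathcal M)b$ solves the resonant equation up to a coefficient error $O(K^2/\lambda^2)$. The integral of this error is $O(K^2\beta)$.

By Gronwall's inequality, the solution of (13) differs from the resonant solution by $O_K(\beta+\lambda^{-1})$, uniformly in $r$, $k$ and $\theta$. Taking $A$ large completes the proof. ∎

*Proof of Proposition 2.* Use the device of Section 6. Put $L=R2^{pS}$, the value of $z$ at time $t_S$. In every box $B_J+\ell$ of generation $S$, continue with the waiting device until $z=4L$. Let $V$ and $m$ be the corresponding functions from (4), restricted to $r\ge R$.

Define real functions $G$ and $G_J$ on the sphere by
$$\mathcal J(Q^{-n/2}\zeta)=r^{-n/2}e^{ikr}G(\hat x),\qquad\mathcal JF_J=r^{-n/2}e^{ikr}G_J(\hat x).$$
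On $\Gamma$ we have $r/z=1+o(1)$, and surface measure is $(1+o(1))R^{-n/2}dy$. Also
$$\|Q^{-n/2}\zeta-\mathbf e_{(0,Q)^n}\|+\|\mathcal D(Q^{-n/2}\zeta)\|=O_{s_0}(Q^{-1/2}).$$
These facts give the assertions about $G$ in (a).

As $S\to\infty$, we have $\beta=2^{-S}|I|\to0$ and $\beta L\ge R|I|\to\infty$. So Lemma 7 applies, with $r_0=2L$, to every band $J$ of generation $S$. Obtain $V_\theta$ by adding the potential $W_\theta(r)$ for $J$ to $V$ on the cones over the boxes $B_J+\ell$. Add $1/L$ to $m$ on $\Gamma\cap\{3L<r<4L\}$. By (5),
$$|W_\theta|\le CAR^{-1/2}2^{-(1+p)S/2}=CAR^{\gamma-1/2}L^{-\gamma}\le CAS^{200}L^{-\gamma},$$
and $S\le C\log L$. The initial device contributes $O_{s_0}(1/r)$ to $|V|+m$. Together with (12), these bounds prove the rest of (a).

For $k\in I_S\cap J$, let $\psi$ be the wave in the device, extended as a constant in time for $t\le-2$. Put $\vartheta_S(k)=\vartheta_J(k)-\vartheta_{\rm out}(k)$. For $r\le2L$ define
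$$u=\operatorname{Re}\big(e^{i(\vartheta_S(k)+\theta)}\mathcal J\psi\big).$$
This has the required form for $r\le R$. Near $r=2L$ it equals $r^{-n/2}G_J\cos(kr+\vartheta_J(k)+\theta)$. Continue it for $r\ge2L$ by
$$u=r^{-n/2}G_J(\hat x)\,\widetilde Y(r),\qquad\widetilde Y(r)=\chi(4-r/L)\,Y(r),$$
with $Y$ from Lemma 7. In this region,
$$(H_{V_\theta}-k^2)u=r^{-n/2}G_J\big(-\widetilde Y''+W_\theta\widetilde Y-k^2\widetilde Y\big)+\widetilde Y\,(-\Delta+V)(r^{-n/2}G_J).$$

We now estimate the integral in (b), using $|e_1+e_2|^2/(m_1+m_2)\le|e_1|^2/m_1+|e_2|^2/m_2$.

* By (4), the region $R<r\le2L$ contributes at most $Cs_0^{-2}+o(1)$.
* The second term above has modulus at most $A$ times that of the residual of the last waiting device. With the weight of that device, it contributes at most $CA^2S^{-6}=o(1)$.
* The first term is supported in $3L\le r\le4L$, where $|Y|+|Y'|\le\varepsilon'$. With the weight $1/L$, it contributes at most $C\varepsilon'^2$.

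Choose $s_0$ large and $\varepsilon'$ small in terms of $\varepsilon$, and then let $S$ be large. This proves (b) and the bound $|I\setminus I_S|\le\varepsilon$. Proposition 2, and with it Theorem 1, is proved. ∎

## References

[BP] K. Beauchard, E. Pozzoli, *Small-time approximate controllability of bilinear Schrödinger equations and diffeomorphisms*, arXiv:2410.02383.

[BR] J. Behrndt, J. Rohleder, *Spectral analysis of selfadjoint elliptic differential operators, Dirichlet-to-Neumann maps, and abstract Weyl functions*, Adv. Math. 285 (2015).

[BY] S. Becker, M. Yang, *Lenses make many points: Pure point spectrum disproves Simon's $L^2$ conjecture*, arXiv:2610.31637.

[CK] M. Christ, A. Kiselev, *Absolutely continuous spectrum for one-dimensional Schrödinger operators with slowly decaying potentials: some optimal results*, J. Amer. Math. Soc. 11 (1998).

[D1] S. Denisov, *Absolutely continuous spectrum of multidimensional Schrödinger operator*, Int. Math. Res. Not. (2004).

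[D2] S. Denisov, *Multidimensional $L^2$ conjecture: a survey*, arXiv:1203.4255.

[DK] P. Deift, R. Killip, *On the absolutely continuous spectrum of one-dimensional Schrödinger operators with square summable potentials*, Comm. Math. Phys. 203 (1999).

[DN] A. Duca, V. Nersesyan, *Bilinear control and growth of Sobolev norms for the nonlinear Schrödinger equation*, J. Eur. Math. Soc.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators II*, Springer, 1983.

[KLS] A. Kiselev, Y. Last, B. Simon, *Modified Prüfer and EFGP transforms and the spectral analysis of one-dimensional Schrödinger operators*, Comm. Math. Phys. 194 (1998).

[M] R. Melrose, *Geometric Scattering Theory*, Cambridge University Press, 1995.

[P] G. Perelman, *Stability of the absolutely continuous spectrum for multidimensional Schrödinger operators*, Int. Math. Res. Not. (2005).

[R] C. Remling, *The absolutely continuous spectrum of one-dimensional Schrödinger operators with decaying potentials*, Comm. Math. Phys. 193 (1998).

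[S1] B. Simon, *Operators with singular continuous spectrum: I. General operators*, Ann. of Math. 141 (1995).

[S2] B. Simon, *Schrödinger operators in the twenty-first century*, in Mathematical Physics 2000, Imperial College Press, 2000.
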